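\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
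\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\ov}{\overline}

\begin{document}

\title[Tate--Shafarevich groups and the Tate conjecture]{Tate--Shafarevich groups and the Tate conjecture for divisors in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C25 (Primary) 14F22, 11G35, 11G10, 14J27 (Secondary)}
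\keywords{Tate conjecture, Brauer groups, Tate--Shafarevich groups, elliptic surfaces, Diophantine approximation}

\begin{abstract}
We prove that the finiteness of Tate--Shafarevich groups over number fields implies the Tate conjecture for divisors over all finitely generated fields of characteristic $0$, and that it is equivalent to Artin's conjecture on Brauer groups of regular schemes proper and flat over $\bbZ$. Unconditionally, we prove the Tate conjecture in characteristic $0$ for all elliptic surfaces, hence for all surfaces not of general type, and for cyclic covers of the plane branched along a smooth curve. These results follow from a Lefschetz theorem, proved by Diophantine approximation: on a surface over a number field, only finitely many unramified Brauer classes vanish on a given ample curve.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Three conjectures}

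Let $X$ be a smooth projective geometrically connected variety over a finitely generated field $k$, and let $\ell$ be a prime invertible in $k$. This paper compares the following conjectures (see \cite{Ta1,Ta2}).

\begin{conjecture*}[$\mathrm{T}^1(X,\ell)$]
The map $\Pic(X)\otimes\bbQ_\ell\to\rH^2(\ov X,\bbQ_\ell(1))^{G_k}$ is onto.
\end{conjecture*}

\begin{conjecture*}[Tate--Shafarevich]
For an abelian variety $A$ over a number field $K$, the group $\Sha(A/K)$ is finite.
\end{conjecture*}

\begin{conjecture*}[Artin]
For a regular scheme $\sX$ proper and flat over $\bbZ$, the group $\Br(\sX)$ is finite.
\end{conjecture*}

The first holds if and only if $\Br(\ov X)^{G_k}(\ell)$ is finite \cite[Prop.\,2.1]{Qin}. Skorobogatov and Zarhin \cite{SZ} asked whether all of $\Br(\ov X)^{G_k}$ is finite when $k$ has characteristic $0$.

In positive characteristic the analogues of these three statements are forms of a single problem, because a surface over a finite field can be viewed as a curve over a global field. Ertl, Keller and Qin \cite{EKQ} extended this comparison to arbitrary finitely generated fields $F$. They use the groups
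\[
\Br_{\nr}(F)=\bigcap_v\Br(\sO_v),\qquad
\Sha(A/F)=\ker\Big(\rH^1(F,A)\to\prod_v\rH^1(F_v^{\mathrm{sh}},A)\Big),
\]
where $v$ runs over the discrete valuations of $F$. Over a number field the second group contains the classical one with finite index.

In characteristic $0$, the results of \cite{EKQ,Qin} split Artin's conjecture into two parts: the Tate--Shafarevich conjecture, and the finiteness of $\Br(\ov X)^{G_k}$. To our knowledge, no implication between the two parts was known. A pencil on a surface over a number field $K$ only leads to an abelian variety over $K(t)$, which is not a global field. We prove that the first part implies the second. For a given surface the proof needs only one Tate--Shafarevich group, and often it needs none.

\subsection*{Main Theorems}

\subsubsection*{Tate--Shafarevich groups and the Tate conjecture}
For a set of primes $\Pi$, write $M(\Pi)$ for the $\Pi$-primary part of a torsion group $M$. The cases of interest are a single prime and the set of all primes.

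\begin{theorem*}[A]
For any set of primes $\Pi$ the following are equivalent.
\begin{itemize}
\item[(1)] $\Sha(A/K)(\Pi)$ is finite for all abelian varieties over number fields.
\item[(2)] $\Br(\sX)(\Pi)$ is finite for all regular schemes $\sX$ proper and flat over $\bbZ$.
\item[(3)] $\Sha(A/F)(\Pi)$ is finite for all abelian varieties over finitely generated fields of characteristic $0$.
\end{itemize}
If they hold, then for every smooth projective geometrically connected variety $X$ over a finitely generated field $k$ of characteristic $0$, the group $\Br(\ov X)^{G_k}(\Pi)$ is finite, and $\mathrm T^1(X,\ell)$ is true for all $\ell\in\Pi$.
\end{theorem*}

\begin{remark*}
Qin reduced Artin's conjecture to schemes of dimension $3$ \cite[Thm.\,1.5]{Qin}. Using \cite{OS}, he also deduced it from the Tate--Shafarevich conjecture together with the integral Mumford--Tate conjecture \cite[Cor.\,1.4]{Qin}. Theorem~A reduces it to dimension $2$ and removes the Mumford--Tate hypothesis.
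\end{remark*}

\subsubsection*{Unconditional cases}

\begin{theorem*}[B]
Let $X$ be a smooth projective geometrically connected surface over a finitely generated field $k$ of characteristic $0$. Assume one of the following.
\begin{itemize}
\item[(1)] $\ov X$ has a fibration in curves of genus one.
\item[(2)] $\ov X$ has an effective ample divisor, or a fibre of a fibration, all of whose components are rational curves.
\item[(3)] $\ov X$ has an automorphism of finite order which fixes an effective ample divisor pointwise and fixes no non-zero regular $2$-form.
\end{itemize}
Then $\Br(\ov X)^{G_k}$ is finite, and $\mathrm T^1(X,\ell)$ holds for every prime $\ell$.
\end{theorem*}

\begin{corollary*}[C]
The conclusion of Theorem~B holds for every surface not of general type. Moreover, $\Sha(E/F)$ is finite for every elliptic curve $E$ with non-constant $j$-invariant over the function field $F$ of a curve over a number field.
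\end{corollary*}

\begin{remark*}
In characteristic $0$, Conjecture $\mathrm T^1$ was proved for abelian varieties by Faltings \cite{Fa}, for K3 surfaces by Tankeev and Andr\'e (see \cite{An1}), and for varieties with $h^{2,0}=1$ moving in a suitable family by Moonen \cite{Mo}. Automorphic methods cover certain modular surfaces, starting with \cite{HLR}, and some special elliptic surfaces \cite{DWW}. The finiteness of $\Br(\ov X)^{G_k}$ for abelian varieties and K3 surfaces is proved in \cite{SZ}. Theorem~B puts no restriction on the geometric genus. For a general surface of general type our result remains conditional. We prove nothing about $L$-functions or about positive characteristic.
\end{remark*}

\subsubsection*{A Lefschetz theorem for Brauer groups}
For $X$ smooth, projective and integral over a number field $K$, put $\Br_\nr(X)=\Br_\nr(K(X))$. This is a subgroup of $\Br(X)$. The results above are consequences of the next theorem.

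\begin{theorem*}[D]
Let $X$ be a smooth projective geometrically connected surface over a number field $K$. Let $Z\subset X$ be a reduced curve, let $Z_i$ be the normalisations of its irreducible components, and put
\[
\sK=\ker\Big(\Br_\nr(X)\longrightarrow\bigoplus_i\Br(Z_i)\Big).
\]
\begin{itemize}
\item[(1)] If $Z$ is the support of a closed fibre of a fibration $\rho\colon X\to C$, then $d\sK\subseteq\rho^*\Br(K(C))$ for some integer $d\geqslant1$.
\item[(2)] If $Z$ is the support of an effective ample divisor, then $\sK$ is finite.
\end{itemize}
\end{theorem*}

\begin{corollary*}[E]
In either case of Theorem~D, suppose that $\Sha(\Jac Z_i)(\Pi)$ is finite for all $i$, where $Z_i$ is viewed over its field of constants. Then $\Br(\ov X)^{G_K}(\Pi)$ is finite.
\end{corollary*}

\begin{remark*}
The method descends from the arithmetic algebraisation theorems of the Chudnovskys \cite{CC}, Andr\'e \cite{An3}, Bost \cite{Bo2} and Bost--Charles \cite{BC}, and from the transcendence proof of the isogeny theorem by Masser--W\"ustholz \cite{MW}. That such theorems are arithmetic Lefschetz theorems is Bost's point of view \cite{Bo1,Bo3}. They start from a whole formal germ with rational coefficients, and a Brauer class does not provide one. We use instead a jet of fixed order, produced by the box principle, and estimates that are uniform in the order of the class. The use of Seshadri constants alongside a Liouville inequality is in the spirit of McKinnon--Roth \cite{MR}. The passage from $\Br_\nr(X)$ to $\Br(\ov X)^{G_K}$, which rests on $p$-adic Hodge theory, is due to \cite{Qin,EKQ}.
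\end{remark*}

\subsection*{Concrete cases}

Case (3) of Theorem~B contains all smooth double planes $w^2=f(x,y,z)$ and all smooth surfaces $w^d=f(x,y,z)$ in $\bbP^3$. Case (2) contains every smooth surface in $\bbP^3$ with a plane section made of rational curves. For an arbitrary surface over a number field, Corollary~E proves $\mathrm T^1(X,\ell)$ as soon as the Mordell--Weil rank equals the $\ell^\infty$-Selmer corank for the Jacobian of one smooth hyperplane section.

\subsection*{Outline of proofs}

In Section~\ref{s1} we turn a class in $\sK$ into a torsor $T$ under an abelian variety over $K(C)$. It has a formal section at the point $c$ below $Z$. It also has a section over a $v$-adic disc around $c$, of radius independent of $T$, for each finite place $v$, and a holomorphic section over an affine part of $C(\bbC)$. These local sections are unrelated to each other.

In Section~\ref{s2} we bound their growth. We then make them agree to a given order $n$, at the price of replacing $T$ by a multiple bounded in terms of $n$. The growth bounds do not depend on $n$ or on $T$.

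In Section~\ref{s3} the product formula yields a divisor on $T$ with very high contact with the common jet. In Section~\ref{s4} we show that, for one sufficiently large $n$, this divisor has a point of high multiplicity. It follows that $T$ has a zero-cycle of bounded degree, and so has bounded order. Section~\ref{s5} deduces the main theorems.

\subsection*{Notation and Terminology}

\subsubsection*{Varieties}
For a variety $X$ over $k$ we put $\ov X=X_{\bar k}$, and $G_k$ is the absolute Galois group. A \emph{fibration} of a surface is a surjective morphism to a smooth projective curve with geometrically connected generic fibre.

\subsubsection*{Number fields}
For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends a standard one on $\bbQ$, and $d_v=[K_v:\bbQ_v]$. From now on $\sO_v$ denotes the ring of integers of $K_v$. We write $\sO_S$ for the ring of $S$-integers and $\bbA$ for the adeles. Vectors carry the maximum norm, and $h$ is the absolute logarithmic Weil height.

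\subsubsection*{Coverings}
Let $A$ be an abelian variety. A \emph{covering of level $N$} is an $A$-torsor $T$ with a morphism $\pi\colon T\to A$ such that $\pi(x+a)=\pi(x)+Na$. Such a $\pi$ exists exactly when $N$ kills the class of $T$. Coverings of level $N$ can be added, subtracted and pushed forward along homomorphisms, and points on them are carried along by these operations.

\section{Brauer classes and torsors}\label{s1}

In this section we state the results on Brauer groups that we quote. We then attach to a Brauer class a torsor with many local points.

\subsection{Unramified Brauer groups}

Let $\sX$ be regular, integral, flat and of finite type over $\bbZ$, with function field $F$. By purity \cite{Ce} we have $\Br_\nr(F)\subseteq\Br(\sX)$, with equality if $\sX$ is proper. Hence $\Br_\nr(F)[n]$ is finite for all $n$ \cite[Prop.\,2.2]{Qin}. So is $\Br(\ov X)[n]$ for a smooth projective variety $X$ in characteristic $0$. The same holds for $\Sha(A/F)[n]$: its preimage in $\rH^1(F,A[n])$ is unramified on a regular model over $\bbZ[1/n]$ on which $A$ has good reduction, and so lies in a finite \'etale cohomology group. For subgroups of these groups, finite exponent therefore implies finiteness. Restriction and corestriction along finite extensions preserve unramified classes (cf.\ \cite[\S\S\,3.8, 6.2]{CTS}).

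\begin{theorem}[Qin, Ertl--Keller--Qin]\label{quoted}
Let $X$ be a smooth projective geometrically connected variety over a number field $K$.
\begin{itemize}
\item[(i)] The map $\Br_\nr(X)\to\Br(\ov X)^{G_K}$ has finite cokernel.
\item[(ii)] If $X$ has a regular proper flat model over $\sO_K$, then $\Br_\nr(X)(\Pi)$ is finite if and only if $\Sha(\Pic^0_X/K)(\Pi)$ and $\Br(\ov X)^{G_K}(\Pi)$ are finite.
\item[(iii)] Let $\Gamma$ be a smooth projective connected curve with a rational point and Jacobian $J$ over a finitely generated field $F$ of characteristic $0$. The image of $\Br_\nr(F(\Gamma))$ in $\rH^1(F,J)=\Br(\Gamma)/\Br(F)$ contains $d\,\Sha(J/F)$ for some $d\geqslant1$.
\end{itemize}
\end{theorem}

In the presence of a regular model, (i) and (ii) are \cite[Thm.\,1.2]{Qin}. In general (i) is \cite[Thm.\,D]{EKQ}. Part (iii) is \cite[Thm.\,3.29, Rem.\,3.30]{EKQ}. The proof of our Theorem~D does not use Theorem~\ref{quoted}.

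\begin{lemma}\label{restrict}
Let $X$ be as above and let $Z\to X$ be a morphism from a smooth projective integral curve. There is $d\geqslant1$ such that $d\alpha|_Z\in\Br_\nr(Z)$ for all $\alpha\in\Br_\nr(X)$.
\end{lemma}

\begin{proof}
By \cite{dJ1} there is an alteration $X_1\to X$ such that $X_1$ has a regular projective model over $\bbZ$. Lift $Z\to X$ to $Z'\to X_1$ for a finite cover $Z'\to Z$. The class $\alpha$ extends to the model, so $\alpha|_{Z'}$ is unramified by the valuative criterion. Now take the corestriction to $Z$.
\end{proof}

\subsection{Semistable models}

A semistable curve is \emph{split} if, in every fibre, the nodes are rational and the components are smooth and geometrically irreducible.

\begin{notation}\label{model}
Let $K$ be a totally imaginary number field. Let $\sC$ be a regular projective model over $\sO_K$ of a smooth geometrically connected curve $C$. Put $F=K(C)$, and fix $c\in C(K)$ with a uniformiser $s\in F$. Let $\sX\to\sC$ be a projective split semistable curve with $\sX$ regular. Assume that its generic fibre $\Gamma$ is smooth and has an $F$-point, and put $J=\Jac\Gamma$.

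For a finite place $v$, let $R_v$ be the completed local ring of $\sC$ at the specialisation of $c$ at $v$. As $\sC$ is smooth along the section $c$, we have $R_v=\sO_v[[s_v]]\subset K_v[[s]]$ for a uniformiser $s_v\in F$ at $c$. We can take $s_v=s$ for almost all $v$.
\end{notation}

Since $\Gamma(F)\neq\emptyset$, a class $\alpha\in\Br(\sX)$ defines a $J$-torsor $T_\alpha$, additively in $\alpha$. It has a point over a field $F'\supseteq F$ if and only if $\alpha|_{\Gamma_{F'}}$ comes from $\Br(F')$.

\begin{proposition}\label{localpoints}
Suppose that $\alpha\in\Br(\sX)$ vanishes on each component of the fibre over $c$. Then $T_\alpha$ has a point over $K((s))$ and over $\Frac R_v$ for every finite $v$. For every embedding $K\to\bbC$, it has a point over the completion of $\bbC(C)$ at each point of $C(\bbC)$.
\end{proposition}

\begin{proof}
Each of these fields is the fraction field of a complete local ring $R$ over $\sC$. We show that $\alpha$ vanishes on $\sX_R$. Let $Y$ be the closed fibre. The class $\alpha$ vanishes on the components of $Y$, either by hypothesis or because smooth proper curves over finite or algebraically closed fields have trivial Brauer group. Let $\nu$ be the normalisation map of $Y$. The cokernel of $\bbG_m\to\nu_*\bbG_m$ is a sum of copies of $\bbG_m$ at the nodes, so Hilbert's Theorem 90 gives $\alpha|_Y=0$.

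Thus $Y$ carries an $\alpha$-twisted line bundle. It lifts successively to all thickenings of $Y$, because the obstructions lie in $\rH^2$ of coherent sheaves on a curve. By Gabber's theorem $\alpha$ is represented by an Azumaya algebra on $\sX_R$. Grothendieck's existence theorem, applied to modules over this algebra, algebraises the formal twisted line bundle.
\end{proof}

The functor $\sJ=\Pic^0_{\sX/\sC}$ is a semi-abelian scheme, and over $C$ it is the identity component of the N\'eron model of $J$ \cite[9.4/1, 7.4/3]{BLR}. The toric part of $\sJ_c$ is split.

\begin{lemma}\label{components}
The group $J(\Frac R_v)/\sJ(R_v)$ is finitely generated for every finite $v$. There is an integer $e\geqslant1$ which kills it for almost all $v$.
\end{lemma}

\begin{proof}
A point of $J(\Frac R_v)$ is a line bundle of degree $0$, and it extends to the regular scheme $\sX_{R_v}$. The extension lies in $\sJ(R_v)$ if its multidegree on the closed fibre is zero. This proves the first claim.

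For almost all $v$, the closures of the components of $\sX_c$ are Cartier divisors which reduce to the components of the closed fibre. Their multidegrees are the rows of the intersection matrix of $\sX_c$. These rows span a subgroup of finite index $e$ in the group of multidegrees of total degree $0$.
\end{proof}

\section{Local sections and their jets}\label{s2}

The aim of this section is Proposition~\ref{dirichlet}, which makes the local sections of a torsor agree to a prescribed order while keeping their growth under control.

\subsection{Set-up}\label{setup}

Keep Notation~\ref{model}. Fix a surjection $\varphi\colon J\to A$ onto a simple abelian variety over $F$, of dimension $g\geqslant1$. Let $\sG$ be the identity component of its N\'eron model over $C$. The fibre $G=\sG_c$ is an extension of an abelian variety by a split torus $\bbG_m^t$. Replace $e$ by a multiple which also kills all component groups of this N\'eron model. Choose $u\in F$ whose only zero is $c$, with $u=s^q+O(s^{q+1})$, and let $U\subset C$ be the complement of its poles.

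Put $\sO=\sO_{C,c}$. The scheme $\sG_\sO$ is quasi-projective \cite[6.4/1]{BLR}. Let $\sL$ be a high power of a symmetric ample line bundle on it, so that $L=\sL|_A$ is very ample and projectively normal. Choose finitely many sections $\vartheta=(\vartheta_i)$ of $\sL$ which span $\rH^0(A,L)$ and define an immersion of $\sG_\sO$ into a projective space $\bbP_\sO$.

By the theorem of the cube, $(a+b)^*\sL\otimes(a-b)^*\sL\cong\sL^2\boxtimes\sL^2$ on $A\times A$. This also holds on $\sG_\sO\times\sG_\sO$, whose special fibre is an integral principal divisor. Under such an isomorphism
\begin{equation}\label{addition}
\vartheta_i(a+b)\,\vartheta_j(a-b)=B_{ij}(\vartheta(a),\vartheta(b))
\end{equation}
for forms $B_{ij}$ of bidegree $(2,2)$ with coefficients in $F$.

Let $y=(y_1,\dots,y_g)$ be local equations for the zero section of $\sG$ at the origin of $G$. The completed local ring at that point is $K[[s,y]]$, and we let $\xi\in\sG(K[[s,y]])$ be the tautological point.

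Fix a finite set $S$ of places, containing the infinite ones, with the following properties.
\begin{itemize}
\item The ring $\sO_S$ is principal, and $G$ extends over it to an extension of an abelian scheme by $\bbG_m^t$.
\item The smooth group $\sG$, the homomorphism $\varphi\colon\sJ\to\sG$, the bundle $\sL$ with its generating sections $\vartheta$, the cube isomorphism and the coordinates $(s,y)$ spread out compatibly over a Zariski neighbourhood of the section $c$ in $\sC_{\sO_S}$.
\item For $v\notin S$, the integer $e$ kills $J(\Frac R_v)/\sJ(R_v)$. Moreover $R_v=\sO_v[[s]]$, and this ring contains $u$ and a fixed finite set of generators of the $K$-algebra $\sO(U)$.
\end{itemize}

For each place $v$ we now define a normed subring $\sB_v\subset K_v[[s,y]]$ and a point $\xi_v\in\sG(K_v[[s,y]])$.

For finite $v$, let $\sB_v=\sO_v[[s/a_v,y/a_v]]\otimes_{\sO_v} K_v$ with the Gauss norm, and let $\xi_v=\xi$. Here $a_v=1$ if $v\notin S$. If $v\in S$, we take $0\neq a_v\in\sO_v$ so small that the following hold: $R_v\subset\sO_v[[s/a_v]]$, the ring $\sB_v$ contains $\sO(U)$ and $s^q/u$, and it contains the coordinates of $\xi$ in a standard affine chart of $\bbP$ containing the origin of $G$. This is possible because algebraic power series converge near $0$. Define $r>1$ by
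\begin{equation}\label{radius}
\frac{\log r}{q}=1+\frac1{[K:\bbQ]}\sum_{v\nmid\infty}d_v\log|a_v|_v^{-1}.
\end{equation}

For infinite $v$, let $\sB_v$ be the ring of holomorphic functions on $U(\bbC)\times\bbC^g$. We embed it by Taylor expansion at $(c,0)$, and give it the supremum norm on the compact set $\{|u|\leqslant r,\ |y|\leqslant1\}$. Choose $\epsilon_i\in\rH^0(U,\Lie\sG)$ dual to the $dy_i$ at $c$, and put $\xi_v=\exp(\sum y_i\epsilon_i)$.

In all cases $\sB_v$ is an integrally closed domain containing $\sO(U)$. Let $F_v$ be the fraction field of $\sB_v\cap K_v[[s]]$, so that $F\subset F_v\subset K_v((s))$. For finite $v$ it contains $\Frac R_v$. For infinite $v$ it is the field of meromorphic functions on $U(\bbC)$.

\emph{Until the end of Section~\ref{s4}, the letters $\kappa,\kappa_1,\dots$ denote positive constants, and $\kappa$ may change from line to line. They never depend on the torsor or on the integers $N$, $n$, $m$ below.}

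\subsection{Growth of sums}

Let $\Phi\in\sG(K_v[[s,y]])$. A \emph{representative} of $\Phi$ is the vector $\Theta$ of power series obtained from $\Phi^*\vartheta$ by trivialising $\Phi^*\sL$. Note that $\Theta(0)\neq0$. Put
\[
\size_v(\Phi)=\inf\ \log\big(\|\Theta\|_v/|\Theta(0)|_v\big)\in[0,\infty],
\]
where $\Theta$ runs over the representatives with entries in $\sB_v$. A point of finite size belongs to $A(\Frac\sB_v)$. We call a set of points $\Phi$ \emph{bounded} if their sizes are bounded and the values $\Phi(0)$ lie in a compact subset of $G(K_v)$.

The subgroup $(K_v^\times)^t$ of $G(K_v)$ is closed and cocompact. Hence $\log|\cdot|_v$ extends to a proper continuous homomorphism $\lambda_v\colon G(K_v)\to\bbR^t$.

\begin{lemma}\label{growth}
Let $v\in S$ and let $E$ be a bounded set containing $0$. Then sums of $N$ elements of $E\cup-E$ have size $O(N^2)$. Similarly, if $E\subset G(\sO_S)$ is finite, such sums have height $O(N^2)$.
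\end{lemma}

\begin{proof}
Let $a,b\in G(K_v)$, and trivialise $\sL$ at $a$ and $b$. We claim that
\begin{equation}\label{parallelogram}
\left|\log\frac{|\vartheta(a+b)\otimes\vartheta(a-b)|_v}{|\vartheta(a)|_v^2\,|\vartheta(b)|_v^2}\right|\leqslant\kappa\,\big(1+|\lambda_v(a)|+|\lambda_v(b)|\big).
\end{equation}
Cover the $K_v$-points of the abelian quotient of $G$ by finitely many compact sets, each inside an affine open $V$ over which $G\cong\bbG_m^t\times V$ and $\sL$ is trivial. On a product of two such charts, the numerator and the denominator are each the maximum of finitely many regular functions without a common zero. These functions are Laurent polynomials in the torus variables, which gives an upper bound of the required shape for each maximum. The Nullstellensatz then gives the lower bound. This proves \eqref{parallelogram}.

Let $\Theta,\Theta'$ be representatives of $\Phi,\Psi$ with entries in $\sB_v$. By \eqref{addition}, the matrix $(B_{ij}(\Theta,\Theta'))$ has entries in $K_v[[s,y]]$. Pick an entry of largest absolute value at $0$. Its column represents $\Phi+\Psi$ and its row represents $\Phi-\Psi$.

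There are a fixed $\delta\in\sO(U)$ with $\delta(c)=1$ and a fixed $l\geqslant0$ such that the forms $u^l\delta B_{ij}$ have coefficients in $\sO(U)$. If an element of $\sB_v$ is divisible by $u^l$ in $K_v[[s,y]]$, the quotient lies in $\sB_v$ and its norm grows by at most a constant factor. For finite $v$ this is clear, and for infinite $v$ it is the maximum principle. So $\delta B_{ij}(\Theta,\Theta')$ lies in $\sB_v$ and has norm at most $\kappa\|\Theta\|_v^2\|\Theta'\|_v^2$. With \eqref{parallelogram} we obtain
\[
\size_v(\Phi\pm\Psi)\leqslant2\size_v\Phi+2\size_v\Psi+\kappa\big(1+|\lambda_v(\Phi(0))|+|\lambda_v(\Psi(0))|\big).
\]
In particular $-E$ is bounded. Let $b_i$ be the supremum of the sizes of sums of $2^i$ elements of $E\cup-E$. Then $b_{i+1}\leqslant4b_i+O(2^i)$, so $b_i=O(4^i)$. The first claim follows by padding a sum with zeros.

For $v\notin S$ and $a,b\in G(\sO_v)$, the left side of \eqref{parallelogram} vanishes. Summing over all places and using $h\geqslant0$ gives the same recursion for heights.
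\end{proof}

\subsection{Local groups of sections}

For $v\notin S$ put $H_v=\sG(\sO_v[[s]])$. For finite $v\in S$ put $H_v=e\varphi(J(\Frac R_v))$. For infinite $v$, let $H_v$ be the group of holomorphic sections of $\sG$ over $U(\bbC)$. In all cases $H_v\subseteq A(F_v)\cap\sG(K_v[[s]])$.

At an infinite place we use the exponential sequence of sheaves
\[
0\to\mathscr P\to\Lie\sG\to\sG\to0
\]
on $U(\bbC)$. The period sheaf $\mathscr P$ is constructible and $U$ is an affine curve. So $\rH^1(\mathscr P)$ is finitely generated, and $\rH^2(\mathscr P)=\rH^1(\Lie\sG)=0$. This has two consequences. First, $H_v$ is finitely generated modulo the divisible group $\exp\rH^0(\Lie\sG)$. Second, $\rH^1(\sG)=0$. The same vanishing holds for the whole N\'eron model, since the quotient by $\sG$ has finite support, and it holds equally for $J$ in place of $A$.

\begin{lemma}\label{localgroups}
Let $v\in S$. The point $\xi_v$ has finite size. There is a bounded set $E_v\subset A(F_v)\cap\sG(K_v[[s]])$ containing $0$ such that:
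\begin{itemize}
\item[(a)] for every $N$, each element of $H_v$ is congruent modulo $NH_v$ to a sum of $N$ elements of $E_v\cap H_v$;
\item[(b)] for every $n$, the image of $E_v$ in $\sG(K_v[s]/s^{n+1})$ is a neighbourhood of $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $v$ is infinite. Extend $\sL$ to $\sG|_U$ so that the $\vartheta_i$ are regular. Let $\Phi\colon U(\bbC)\times\bbC^g\to\sG$ be a holomorphic map over $U$. By Cartan's Theorem A, $\Phi^*\sL^{-1}$ has a global section that does not vanish at $(c,0)$, so $\Phi$ has finite size. This applies to $\xi_v$ and to the elements of $H_v$. Let $P_1,\dots,P_k$ generate $H_v$ modulo $\exp\rH^0(\Lie\sG)$. A combination $\sum n_jP_j$ with $0\leqslant n_j<N$ is a sum of $N$ subset sums of the $P_j$. So the finite set of subset sums satisfies (a).

Suppose that $v$ is finite. Then $\xi_v$ has finite size by the choice of $a_v$. So has each element of $H_v$: clear the denominators of its coordinates and divide by a power of $s$. We show that the subgroup $H_v^0=e\varphi(\sJ(R_v))$ is bounded. Extend $(e\varphi)^*\sL$ from $\sJ_\sO$ to a line bundle $\mathscr N$ on the regular scheme $\sJ$, in such a way that the pullbacks of the $\vartheta_i$ are regular. They generate $\mathscr N$ on $\sJ_c$. Over the closure of $c$ in $\sC$, they therefore generate a subsheaf containing $d\mathscr N$ for some integer $d\geqslant1$. For $P\in\sJ(R_v)$, a trivialisation of $P^*\mathscr N$ now gives a representative of $e\varphi(P)$ with $\|\Theta\|_v\leqslant1$ and $|\Theta(0)|_v\geqslant|d|_v$. The values at $s=0$ lie in the image of the compact group $\sJ(\sO_v)$. Thus $H_v^0$ is bounded.

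By Lemma~\ref{components}, $H_v/H_v^0$ is finitely generated. The union of the translates of $H_v^0$ by the subset sums of a set of generators satisfies (a), and it is bounded by Lemma~\ref{growth}.

In both cases, enlarge the set as follows. Fix a small $\eta>0$ and add all points obtained from $\xi_v$ by substituting $y=\nu(s)$, where $\nu\in(\sB_v\cap K_v[[s]])^g$ and $\|\nu\|_v\leqslant\eta$. If $\Theta$ represents $\xi_v$, these points are represented by $\Theta(s,\nu(s))$, so they form a bounded set. The point $\xi_v$ is an analytic chart of $\sG$ at the origin of $G$, and the jets of the $\nu$ fill a neighbourhood of $0$ in $(K_v[s]/s^{n+1})^g$. This gives (b).
\end{proof}

\begin{definition}
A \emph{framing} of a covering $(T,\pi)$ of $A$ consists of a point $Q\in T(K((s)))$ and points $Q_v\in T(F_v)$, one for each place $v$, such that
\[
\pi(Q)\in\sG(K[[s]]),\qquad Q_v-Q\in\sG(K_v[[s]]),\qquad\pi(Q_v)\in H_v.
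\]
\end{definition}

Sums and differences of framed coverings of the same level are framed.

\begin{proposition}\label{framed}
For $\alpha$ as in Proposition~\ref{localpoints}, the torsor $(e\varphi)_*T_\alpha$ underlies a framed covering.
\end{proposition}

\begin{proof}
Choose a covering $\pi_0\colon T_\alpha\to J$ of some level. By Proposition~\ref{localpoints}, $T_\alpha$ has points over $K((s))$ and over $\Frac R_v$ for finite $v$.

Let $v$ be infinite. Then $T_\alpha$ has points over all completions of $\bbC(C)$, hence over all Henselisations. So it defines an \'etale torsor under the N\'eron model of $J$. As we saw above, the associated analytic torsor is trivial on $U(\bbC)$. A trivialisation is a point of $T_\alpha(F_v)$ which locally differs from an algebraic point by a holomorphic section of the N\'eron model. Its image under $\pi_0$ is therefore a holomorphic section of that model.

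Push $\pi_0$ and all these points forward along $e\varphi$. The three conditions hold because $e$ kills the component groups of $A$, and by the choice of $S$ and of the $H_v$.
\end{proof}

\subsection{Matching the jets}

\begin{proposition}\label{dirichlet}
There is a constant $\kappa_1$, and for each $n\geqslant1$ an integer $b(n)$, with the following property. If a torsor underlies a framed covering of level $N$, then its $j$-th multiple, for some $1\leqslant j\leqslant b(n)$, underlies a covering $(T,\pi)$ of level $N$ with points $Q\in T(K((s)))$ and $Q_v\in T(F_v)$ such that:
\begin{itemize}
\item[(i)] $P=\pi(Q)$ lies in $\sG(K[[s]])$, and $h(P(0))\leqslant\kappa_1N^2$;
\item[(ii)] for all $v$, the point $Q_v-Q$ lies in $\sG(K_v[[s]])$ and is zero modulo $s^{n+1}$;
\item[(iii)] $\pi(Q_v)\in\sG(\sO_v[[s]])$ for $v\notin S$, and $\size_v(\pi(Q_v)+N\xi_v)\leqslant\kappa_1N^2$ for $v\in S$.
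\end{itemize}
\end{proposition}

We call a covering with points satisfying (i)--(iii) \emph{$n$-adapted}. It is essential that $\kappa_1$ does not depend on $n$.

\begin{proof}
Let $W$ be the algebraic group of $n$-jets, so that $W(K')=\sG(K'[s]/s^{n+1})$. It is an extension of $G$ by a vector group $W_0$. By smoothness, every point of $W(K)$ lifts to $\sG(K[[s]])$, and for $v\notin S$ every point of $W(\sO_v)$ lifts to $H_v$.

We first normalise an arbitrary framed covering of level $N$. Let $\delta_v\in W(K_v)$ be the jet of $Q_v-Q$. Then $N\delta_v$ is the jet of $\pi(Q_v)-P$, so it is integral for almost all $v$. For $v\notin S$ of residue characteristic $p$, the group $W(K_v)/W(\sO_v)$ is an extension of $\bbZ^t$ by a $p$-primary group. It has no $N$-torsion if $p\nmid N$. Hence $\delta=(\delta_v)$ lies in $W(\bbA)$. Now make the following changes, in order.
\begin{enumerate}
\item For $v\in S$, translate $Q_v$ by an element of $H_v$ so that $\pi(Q_v)$ is a sum of $N$ elements of $E_v$.
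\item Translate $Q$ by an element of $\sG(K[[s]])$ so that $\delta_v(0)\in G(\sO_v)$ for all $v\notin S$. This is possible because $\sO_S$ is principal. It implies $P(0)\in G(\sO_S)$.
\item The group $G(\sO_S)$ is finitely generated, by the Mordell--Weil and unit theorems. Let $E_0$ be the set of subset sums of fixed generators. Translate $Q$ by a lift of an element of $G(\sO_S)$ so that $P(0)$ is a sum of $N$ elements of $E_0$.
\end{enumerate}
For $v\in S$ we now have $N\lambda_v(\delta_v(0))=\lambda_v(\pi(Q_v)(0)-P(0))=O(N)$. So $\delta(0)$ lies in a fixed compact subset of $G(\bbA)$. The map $W(\bbA)\to G(\bbA)$ is open and surjective, and $W_0(\bbA)/W_0(K)$ is compact. We can therefore translate $Q$ by a point which is zero modulo $s$ so that $\delta$ lies in a compact set $\Omega_n\subset W(\bbA)$. This set depends on $n$, but not on the covering or on $N$.

By Lemma~\ref{localgroups}\,(b), the image $\mathscr U$ of $\prod_{v\in S}E_v\times\prod_{v\notin S}H_v$ in $W(\bbA)$ is a neighbourhood of $0$. Choose an open neighbourhood $\mathscr U'$ of $0$ with $\mathscr U'-\mathscr U'\subseteq\mathscr U$, and cover $\Omega_n$ by $b(n)$ translates of $\mathscr U'$.

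Normalise each of the first $b(n)+1$ multiples of the given framed covering. Two of the resulting adeles lie in the same translate. The difference of these two coverings is a framed covering of the $j$-th multiple of the torsor, with $1\leqslant j\leqslant b(n)$, and its adele $\delta$ lies in $\mathscr U$. Subtract from each $Q_v$ a lift of $\delta_v$, taken in $E_v$ for $v\in S$ and in $H_v$ otherwise. Then (ii) holds, and so does (iii) for $v\notin S$.

Finally, $P(0)$ is a sum of $2N$ elements of $\pm E_0$. For $v\in S$, the point $\pi(Q_v)+N\xi_v$ is a sum of $4N$ elements of $\pm(E_v\cup\{\xi_v\})$. These sets do not depend on $n$, so Lemma~\ref{growth} gives the remaining bounds.
\end{proof}

\section{The auxiliary divisor}\label{s3}

In this section we use the product formula to construct a divisor on an $n$-adapted covering which has high contact with the jet of $Q$.

Let $(T,\pi,Q,(Q_v))$ be $n$-adapted of level $N$. We regard the $\vartheta_i$ as sections of $\pi^*L$. Since $\pi$ has degree $N^{2g}$, for some $m_0$ there are $N^{2g}$ sections $\tau_l\in\rH^0(T,\pi^*L^{m_0})$ that are linearly independent over $F(A)$. They satisfy homogeneous monic equations over $F[\vartheta]$. After multiplying them by an element of $F^\times$, we may assume that all coefficients of these equations lie in $\sO(U)$, and in $\sO_v[[s]]$ for every $v\notin S$. Number the $\vartheta_i$ so that $\vartheta_0,\dots,\vartheta_g$ are algebraically independent over $F$.

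For $m\geqslant m_0$ put $M=mN^2$ and $m'=m+m_0$. We consider sections
\begin{equation}\label{aux}
f=\sum_{l,I,k}c_{l,I,k}\;u^k\,\vartheta^I\,\tau_l\ \in\ \rH^0(T,\pi^*L^{m'}),\qquad c_{l,I,k}\in\bbZ,
\end{equation}
where $0\leqslant k<M$ and $\vartheta^I$ runs over the monomials of degree $m$ in $\vartheta_0,\dots,\vartheta_g$. The sections $u^k\vartheta^I\tau_l$ are linearly independent over $K$, and there are at least $M^{g+1}/g!$ of them.

Fix a representative $\Theta$ of $P+N\xi$ over $K[[s,y]]$. Evaluating $f$ at $Q+\xi$ in this trivialisation gives an element $\hat f$ of $\Frac K[[s,y]]$. It is integral over $K[[s,y]]$, so
\[
\hat f=\sum a_{i\bj}\,s^iy^\bj\in K[[s,y]].
\]
Give $s^iy^\bj$ the \emph{weight} $i+n|\bj|$. The weight of $f$ is the least weight occurring in $\hat f$.

\begin{proposition}\label{auxiliary}
There is a rational number $0<\varepsilon<1$ with the following property. For every $n\geqslant1$, every $n$-adapted covering and all sufficiently large $m$, some non-zero section \eqref{aux} has weight at least $\varepsilon nM$.
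\end{proposition}

\begin{proof}
The threshold for $m$ may depend on the covering. Let $f$ be as in \eqref{aux} with all $|c_{l,I,k}|\leqslant\exp M$.

\emph{Local expansions.} By condition (iii), the point $\pi(Q_v)+N\xi_v$ has a representative $\Theta_v$ with entries in $\sB_v$ and $|\Theta_v(0)|_v=1$, such that $\|\Theta_v\|_v\leqslant\exp(\kappa N^2)$ for $v\in S$ and $\|\Theta_v\|_v=1$ for $v\notin S$. Evaluate sections at $Q_v+\xi_v\in T(\Frac\sB_v)$ in this trivialisation. The value of $\tau_l$ lies in $\Frac\sB_v$ and is integral over $\sB_v$, so it lies in $\sB_v$. For $v\notin S$ the same argument puts it in $\sO_v[[s,y]]$. These values do not depend on $m$. So for large $m$ the value $f_v$ of $f$ satisfies
\begin{equation}\label{localnorm}
\|f_v\|_v\leqslant\exp(\kappa M)\quad(v\in S),\qquad\|f_v\|_v\leqslant1\quad(v\notin S).
\end{equation}

\emph{Comparison of initial terms.} By condition (ii), the $i$-th coordinate of $(Q_v-Q)+\xi_v$ is $y_i$ plus terms of weight greater than $n$. Substituting these coordinates for $y$ is an automorphism of $K_v[[s,y]]$ over $K_v[[s]]$ which preserves the part of least weight of every series. It takes $Q+\xi$ to $Q_v+\xi_v$, and $\Theta$ to a unit multiple of $\Theta_v$. Hence $\hat f$ and $f_v$ have the same least weight. The part of least weight of $\hat f$ is that of $f_v$ times a scalar of absolute value $|\Theta(0)|_v^{m'}$.

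\emph{Bounds for a coefficient.} Suppose that $f$ has weight at least $i+n|\bj|$, and let $a$ be the coefficient of $s^iy^\bj$ in $f_v$. For finite $v$ we have $|a|_v\leqslant\|f_v\|_v|a_v|_v^{-i-|\bj|}$.

For infinite $v$, the coefficient of $y^\bj$ in $f_v$ is a holomorphic function $\phi$ on $U(\bbC)$. By Cauchy's inequality it is bounded by $\|f_v\|_v$ on $\{|u|\leqslant r\}$, and it vanishes to order at least $i$ at $c$. The maximum principle for $\phi^q/u^i$ gives $|a|_v\leqslant\|f_v\|_v\,r^{-i/q}$.

Combining these bounds with \eqref{localnorm}, we get $|a_{i\bj}|_v\leqslant\beta_v$, where
\[
\beta_v=|\Theta(0)|_v^{m'}\cdot
\begin{cases}
1&v\notin S,\\
\exp(\kappa M)\,|a_v|_v^{-i-|\bj|}&v\in S\text{ finite},\\
\exp(\kappa M)\,r^{-i/q}&v\text{ infinite}.
\end{cases}
\]
Condition (i) gives $m'h(P(0))\leqslant2\kappa_1M$. By \eqref{radius} it follows that, for $|\bj|\leqslant M$,
\[
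\sum_vd_v\log\beta_v\leqslant\kappa M-i.
\]
If $\prod\beta_v^{d_v}<1$, the only element of $K$ satisfying the bounds $\beta_v$ is $0$. Otherwise at most $\kappa\prod\beta_v^{d_v}$ elements satisfy them \cite[V, \S1]{La}. So $a_{i\bj}$ lies in a set, independent of $f$, with at most $\exp(\max(0,\kappa_2M-i))$ elements.

\emph{Counting.} There are at least $\exp(M^{g+2}/g!)$ sections \eqref{aux} with $0\leqslant c_{l,I,k}\leqslant\exp M$, and the estimates above apply to their differences. List the monomials of weight less than $\varepsilon nM$ by increasing weight. They all have $|\bj|<\varepsilon M$. Once the earlier coefficients of $\hat f$ are fixed, $a_{i\bj}$ takes at most $\exp(\max(0,\kappa_2M-i))$ values. The number of possible lists of coefficients is therefore at most
\[
\exp\big((\varepsilon M+1)^g(\kappa_2M+1)^2\big).
\]
Choose $\varepsilon$ with $\varepsilon^g\kappa_2^2<1/g!$. For large $m$, two distinct sections then have the same list, and we take their difference.
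\end{proof}

\section{Bounding the order of a torsor}\label{s4}

The arguments of this section are geometric. We find an algebraic point of $T$ which is close to $Q$ compared with its height, and show that the auxiliary divisor is very singular there. This bounds the order of $T$.

\subsection{Approximation by algebraic points}

Put $F'=\bar K(C)$. For $w\in C(\bar K)$, let $\bbC_w$ be a completed algebraic closure of the completion of $F'$ at $w$, with $|\cdot|_w=\exp(-\ord_w)$. Every non-zero integer has absolute value $1$ in $\bbC_w$.

Let $(T,\pi)$ be a covering of level $N$, and let $Q\in T(K((s)))$ satisfy $\pi(Q)\in\sG(K[[s]])$. A closed point $x$ of $T_{F'}$ has $\deg x$ conjugates $x_\sigma\in T(\bbC_w)$ for each $w$. Put
\[
\hgt(x)=\frac1{\deg x}\sum_w\sum_\sigma\log|\vartheta(\pi(x_\sigma))|_w\geqslant0.
\]
For $z\in T(\bbC_c)$ of the form $Q+\xi(s,\eta)$ with $|\eta|_c<1$, put $\delta_n(z)=\min(n,\ord_c\eta_1,\dots,\ord_c\eta_g)$. For all other $z$ put $\delta_n(z)=0$. The \emph{proximity} of $x$ to $Q$ is
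\[
p_n(x)=\frac1{\deg x}\sum_\sigma\delta_n(x_\sigma),
\]
where the sum is over the conjugates at $w=c$.

\begin{lemma}\label{approx}
For every integer $\Lambda\geqslant1$ there is an $n$, independent of $(T,\pi,Q)$ and of $N$, such that $T_{F'}$ has a closed point $x$ with
\[
p_n(x)>\Lambda\big(1+\hgt(x)/N^2\big).
\]
\end{lemma}

\begin{proof}
Let $\mathscr A$ be the closure of $A_{F'}$ in $\bbP\times\ov C$, and let $\sT'$ be its normalisation in $T_{F'}$. Put $\hat\sO=\bar K[[s]]$. Then $\sG_{\hat\sO}$ is open in $\mathscr A_{\hat\sO}$.

The group $\sG(\hat\sO)$ is divisible, so we can write $\pi(Q)=NP'$. Over $\bar K((s))$, the isomorphism $\psi\colon T\to A$ given by $\psi(z)=z-Q+P'$ satisfies $\pi=[N]\circ\psi$. After rigidifying $L$, it identifies $\pi^*L$ with $[N]^*L\cong L^{N^2}$. This bundle has two metrics at $c$: the pullback under $[N]$ of the metric defined by $\vartheta$, and the $N^2$-th power of that metric. Their ratio lies between $\exp(\pm\kappa_3N^2)$. Indeed, the metric defined by $\vartheta$ is within a bounded factor of the canonical metric, for which the two operations agree \cite[\S\,9.5]{BG}.

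We modify $\sT'$ over $c$. For each $k$, the direct image of $\pi^*\sO(k)$ on $\ov C$ is a vector bundle. Replace its lattice at $c$ by $\rH^0(\mathscr A_{\hat\sO},\sO(kN^2))$, using $\psi$. Taking $\operatorname{Proj}$ of the resulting algebra gives a projective model $\sT\to\ov C$ of $T_{F'}$ with a relatively ample line bundle $\mathscr H$. The pair $(\sT,\mathscr H)$ equals $(\sT',\pi^*\sO(1))$ away from $c$, and is isomorphic to $(\mathscr A,\sO(N^2))$ over $\hat\sO$.

Let $\mathfrak f$ be the class of a fibre, and consider the $\bbQ$-divisor classes
\[
H=\mathscr H/N^2+(\kappa_3+1)\mathfrak f\ \text{ on }\sT,\qquad
H'=\pi^*\sO(1)/N^2+(2\kappa_3+1)\mathfrak f\ \text{ on }\sT'.
\]
By the comparison of metrics, the closure $Y_x$ of a closed point $x$ satisfies
\begin{equation}\label{degree}
H\cdot Y_x\geqslant\deg x\cdot\big(1+\hgt(x)/N^2\big).
\end{equation}
So $H$ is nef. The class $H'$ is nef as well, and the same comparison shows that $H'-H$ is effective on a normal model dominating $\sT$ and $\sT'$. Since $\pi$ has degree $N^{2g}$, we obtain
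\[
H^{g+1}\leqslant H'^{\,g+1}=N^{-2}\big(\sO_{\mathscr A}(1)^{g+1}\big)+(g+1)(2\kappa_3+1)(L^g)\leqslant\kappa_4.
\]

The section $Q$ meets the fibre of $\sT$ over $c$ in a smooth point $z_0$. The point $Q+\xi$ identifies the completed local ring at $z_0$ with $\bar K[[s,y]]$. Blow up the ideal $\mathfrak a=(s^n,y_1,\dots,y_g)$, which has multiplicity $n$, and let $E$ be the exceptional Cartier divisor. For $n>\kappa_4\Lambda^{g+1}$ we have
\[
(H-E/\Lambda)^{g+1}=H^{g+1}-n/\Lambda^{g+1}<0.
\]
By Kleiman's theorem \cite[Thm.\,1.4.9]{Laz}, there is an integral curve $\tilde Y$ with $E\cdot\tilde Y>\Lambda\,H\cdot\tilde Y$. It is not contained in $E$, because $-E$ is ample on $E$. So it is the strict transform of a curve $Y$ through $z_0$, and $E\cdot\tilde Y$ is the sum of the orders of $\mathfrak a$ on the branches of $Y$ at $z_0$.

If $Y$ were vertical, $E\cdot\tilde Y$ would be its multiplicity at $z_0$. This is at most its degree in $\bbP$, which equals $H\cdot Y$, a contradiction. So $Y=Y_x$ for a closed point $x$, and $E\cdot\tilde Y=\deg x\cdot p_n(x)$. The lemma now follows from \eqref{degree}.
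\end{proof}

\subsection{A Liouville inequality}

\begin{lemma}\label{liouville}
Let $f$ be a section as in Proposition~\ref{auxiliary}, with $m$ sufficiently large. If $f$ has multiplicity $\mu\leqslant\varepsilon M$ at a closed point $x$ of $T_{F'}$, then
\[
(\varepsilon M-\mu)\,p_n(x)\leqslant\kappa_5M\big(1+\hgt(x)/N^2\big).
\]
\end{lemma}

\begin{proof}
Let $\partial_1,\dots,\partial_g$ be the invariant vector fields on $A$ dual to the $dy_i$ at the origin. They also define vector fields on $T$. For some $\bj$ with $|\bj|=\mu$, the derivative $\partial^\bj f(x)$ is a well-defined non-zero element of the fibre of $\pi^*L^{m'}$ at $x$. Give $\pi^*L$ the metrics $\|\cdot\|_w$ defined by $\vartheta$. The product formula for $F'(x)$ reads
\begin{equation}\label{product}
\frac1{\deg x}\sum_w\sum_\sigma\log\|\partial^\bj f(x_\sigma)\|_w=-m'\hgt(x).
\end{equation}

We first bound every term. Write each $\partial_k(\vartheta_i/\vartheta_j)$ as a polynomial over $F$ in the ratios $\vartheta_\bullet/\vartheta_j$. Let $\gamma_w$ be the maximum of $1$ and the $w$-adic absolute values of all the coefficients. Then $\gamma_w=1$ for almost all $w$. Let $a\in A(\bbC_w)$, and choose $j$ with $|\vartheta_j(a)|_w$ maximal. By induction, the derivatives of order $k$ of $\vartheta_i/\vartheta_j$ at $a$ are bounded by $\gamma_w^k$. Factorials are units, so $\exp$ converges on the ball $|z|_w<\gamma_w^{-1}$ in $\Lie A$, and the functions $(\vartheta_i/\vartheta_j)(a+\exp z)$ are analytic and bounded by $1$ there.

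Apply this to $a=\pi(x_\sigma)$. We have $\pi(x_\sigma+\exp z)=a+\exp(Nz)$ and $|N|_w=1$. Hence $(f/\vartheta_j^{m'})(x_\sigma+\exp z)$ is analytic on the same ball and is bounded by $\sup\|f\|_w$. Cauchy's inequality and \eqref{aux} give
\[
\log\|\partial^\bj f(x_\sigma)\|_w\leqslant\mu\log\gamma_w+M\log^+|u|_w+\max_l\log^+\sup\|\tau_l\|_w.
\]
By the monic equations of the $\tau_l$, the last term is finite for all $w$ and zero for $w\in U$. It does not depend on $m$. So the right-hand sides are non-negative, and for large $m$ their sum over $w$ is at most $\kappa M$.

At $w=c$ there is a better bound for the conjugates with $\delta=\delta_n(x_\sigma)>0$. Write $x_\sigma=Q+\xi(s,\eta)$. We have $|\Theta(s,\eta)|_c=1$, and the $\partial_k$ are $K[[s,y]]$-linear combinations of the $\partial/\partial y_i$. Let $s^iy^{\bj'}$ occur in $\hat f$. Since $\delta\leqslant n$, any $y$-derivative of order at most $\mu$ of this monomial has valuation at $\eta$ at least
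\[
i+\delta(|\bj'|-\mu)\geqslant\frac\delta n\,(i+n|\bj'|)-\delta\mu\geqslant\delta(\varepsilon M-\mu).
\]
So $\log\|\partial^\bj f(x_\sigma)\|_c\leqslant-\delta(\varepsilon M-\mu)$.

Inserting both bounds in \eqref{product} gives $(\varepsilon M-\mu)p_n(x)\leqslant m'\hgt(x)+\kappa M$. Finally, $m'\leqslant2M/N^2$.
\end{proof}

\subsection{A zero-cycle of bounded degree}

We can now prove the main result of this section.

\begin{theorem}\label{bounded}
The $A$-torsors which underlie a framed covering have bounded order in $\rH^1(F,A)$.
\end{theorem}

\begin{proof}
Take $\varepsilon$ from Proposition~\ref{auxiliary}, an integer $\Lambda\geqslant2\kappa_5/\varepsilon$, and then $n$ from Lemma~\ref{approx}. By Proposition~\ref{dirichlet} it suffices to bound the order of $T$ for $n$-adapted coverings $(T,\pi)$.

Choose $x$ by Lemma~\ref{approx}, and choose $f$ by Proposition~\ref{auxiliary} with $m$ large. By Lemma~\ref{liouville} and the choice of $\Lambda$, the multiplicity of $f$ at $x$ exceeds $\varepsilon M/2$. Identify $T_{\bar F}$ with $A_{\bar F}$, and let $\theta$ be the numerical class of $L$. The effective $\bbQ$-divisor
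\[
\Delta=\frac{2g}{\varepsilon M}\operatorname{div}(f)
\]
is defined over $F$ and has multiplicity at least $g$ at $x$. Since $\pi^*L\equiv N^2\theta$, we have $\Delta\equiv\beta\theta$ with $\beta\leqslant4g/\varepsilon$.

Let $\mathscr I$ be the multiplier ideal of $\Delta$. It is defined over $F$, since it can be computed on a log resolution over $F$. It is non-zero, and it is non-trivial at $x$ \cite[Prop.\,9.3.2]{Laz}. Put $k=\lfloor4g/\varepsilon\rfloor+g+1$. By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathscr I\otimes L^k$ is globally generated on $A_{\bar F}$ \cite[Prop.\,9.4.26]{Laz}. Let $V\subset T$ be the union of the components of largest dimension $d$ of the zero set of $\mathscr I$. Then $V$ is non-empty and defined over $F$, and $d<g$. B\'ezout's theorem gives $\theta^d\cdot V\leqslant k^g\theta^g$.

Let $Y\subset A$ be the intersection of $d+1$ general members of $|L|$ through the origin, chosen over the infinite field $F$. Its tangent space at $0$ meets the tangent space of $V$ at a given smooth point only in $0$. So the sum map $V\times Y\to T$ is generically finite on some component. The pushforward of $[V\times Y]$ is therefore a non-zero effective divisor $D$ on $T$, defined over $F$.

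Let $\theta_1,\theta_2$ be the pullbacks of $\theta$ from the two factors. The pullbacks of $\theta$ under the sum and the difference are nef and add up to $2\theta_1+2\theta_2$. Hence
\[
\theta^{g-1}\cdot D\leqslant(2\theta_1+2\theta_2)^{g-1}\cdot[V\times Y]\leqslant(4k)^g(\theta^g)^2.
\]

The stabiliser of $D$ is a proper $F$-subgroup of $A$. It is finite because $A$ is simple, so $D$ is ample. The Hodge-type inequality \cite[Thm.\,1.6.1]{Laz} gives $0<D^g\leqslant(\theta^{g-1}\cdot D)^g$. Thus $T$ has a zero-cycle over $F$ of positive and bounded degree. By restriction and corestriction, this degree kills the class of $T$.
\end{proof}

\section{Proofs of the main theorems}\label{s5}

We first prove the Lefschetz theorem, and then combine it with Theorem~\ref{quoted}.

\subsection{The Lefschetz theorem}

\begin{proof}[Proof of Theorem~D]
(1) Let $\Gamma_0$ be the generic fibre of $\rho$ and $F_0$ its ground field. By de Jong's theorem \cite[Thm.\,5.8]{dJ1}, \cite[Thm.\,2.4]{dJ2}, after a finite extension of $F_0$ the curve $\Gamma_0$ is dominated by the smooth generic fibre of a projective split semistable curve over a projective model of the base. This property survives further alterations of the base. We may therefore make the constant field totally imaginary, give the curve a rational point, and make rational a point above $\rho(Z)$. By resolution of two-dimensional schemes we may then make the base regular, with a strict normal crossings divisor containing the discriminant. Finally \cite[Prop.\,3.6]{dJ1} makes the total space regular. We arrive at the situation of Notation~\ref{model}, with $F/F_0$ finite, a finite morphism $\Gamma\to\Gamma_{0,F}$, and $c$ lying over $\rho(Z)$.

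Let $\alpha\in\sK$. Its pullback to $F(\Gamma)$ is unramified, so it lies in $\Br(\sX)$. Each generic point of $\sX_c$ maps to a point of $Z$. Since $\alpha$ vanishes on the $Z_i$, its values at these finitely many points are killed by an integer $d$ independent of $\alpha$. So $d\alpha$ satisfies the hypothesis of Proposition~\ref{localpoints}.

By Proposition~\ref{framed} and Theorem~\ref{bounded}, the torsor $\varphi_*T_{d\alpha}$ has bounded order for each simple quotient $\varphi\colon J\to A$. Finitely many such quotients define an isogeny from $J$ to their product. Hence $T_\alpha$ has order bounded independently of $\alpha$. In other words, a fixed multiple of $\alpha$ becomes constant on $\Gamma$. Corestriction along $\Gamma\to\Gamma_{0,F}\to\Gamma_0$ takes constant classes to constant classes. So a fixed multiple of $\alpha$ comes from $\Br(F_0)$.

(2) Take a very ample divisor with support $Z$, and the pencil that it spans with a general smooth member of its linear system. Resolving the base points gives a fibration $\rho\colon\tilde X\to\bbP^1$. One fibre consists of the strict transform of $Z$ and of exceptional curves. The base points lie on $Z$, so there is a $d$ such that $d\alpha$ vanishes at all of them for all $\alpha\in\sK$. Then $d\alpha$ vanishes on every exceptional curve.

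By (1), after replacing $d$ by a multiple we have $d\alpha=\rho^*\beta$ with $\beta\in\Br(K(\bbP^1))$. Some exceptional curve dominates $\bbP^1$, and $\beta$ vanishes in its function field. So $\beta$ has bounded order. Thus $\sK$ has finite exponent and is finite.
\end{proof}

\begin{proof}[Proof of Corollary~E]
The groups $\Br_\nr(Z_i)(\Pi)$ are finite by Theorem~\ref{quoted}\,(ii), which for curves is the theorem of Artin and Grothendieck. By Lemma~\ref{restrict} there is then a $d\geqslant1$ with $d\Br_\nr(X)(\Pi)\subseteq\sK$. The image of $\sK$ in $\Br(\ov X)$ has finite exponent, by Theorem~D and Tsen's theorem. We conclude by Theorem~\ref{quoted}\,(i).
\end{proof}

\subsection{Applications}

\begin{lemma}\label{specialise}
Let $X$ be the generic fibre of a smooth projective family with geometrically connected fibres over a smooth integral variety $B$ over a number field, and let $k$ be the function field of $B$. There is a closed point $b\in B$ such that, for every $\Pi$, the finiteness of $\Br(\ov{X_b})^{G_{k(b)}}(\Pi)$ implies that of $\Br(\ov X)^{G_k}(\Pi)$.
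\end{lemma}

\begin{proof}
By Andr\'e's theorem \cite{An2}, \cite[Thm.\,1.1]{MP}, some closed fibre $X_b$ has the same geometric Picard number as $X$. The maximal divisible subgroup of $\Br(\ov X)$ has finite index and equals
\[
\big(\rH^2(\ov X,\hat\bbZ(1))/\NS(\ov X)\otimes\hat\bbZ\big)\otimes\bbQ/\bbZ.
\]
Specialisation identifies it with the corresponding group for $\ov{X_b}$, compatibly with a decomposition group at $b$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Assume (1). We first prove the last assertion. By Lemma~\ref{specialise} we may assume that $k$ is a number field. For curves there is nothing to prove. For surfaces, apply Corollary~E to a smooth hyperplane section. In higher dimension, let $X_1\subset X$ be a smooth surface cut out by hyperplanes. Restriction is an injection of Hodge structures on $\rH^2(-,\bbQ)$. By the Lefschetz theorem on $(1,1)$-classes, it remains injective modulo divisor classes. So $\Br(\ov X)\to\Br(\ov X_1)$ has finite kernel, and the assertion follows.

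Let $F$ be a finitely generated field of characteristic $0$. By \cite{dJ1}, some finite extension of $F$ has a regular projective model over $\bbZ$. By Theorem~\ref{quoted}\,(ii) and the assertion just proved, the unramified Brauer group of this extension has finite $\Pi$-part. Hence $\Br_\nr(F)(\Pi)$ is finite, which gives (2). Every abelian variety over $F$ is an isogeny factor of the Jacobian of a curve with a rational point. So Theorem~\ref{quoted}\,(iii) gives (3).

Clearly (3) implies (1). Finally, (2) implies (1) for Jacobians by Theorem~\ref{quoted}\,(ii), and hence for all abelian varieties.
\end{proof}

\begin{proof}[Proof of Theorem~B]
We may replace $k$ by a finite extension over which the given structure is defined. Each hypothesis persists in the fibres of a suitable spreading out. By Lemma~\ref{specialise} we may therefore assume that $k=K$ is a number field.

Case (2) is Corollary~E, since the Jacobians that occur there are zero.

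Consider case (1). If the fibration is not isotrivial, its $j$-invariant has a pole. The fibre there is a blow-up of a fibre of Kodaira type ${}_mI_n$ or $I_n^*$ with $n\geqslant1$. Its components are rational, so we are in case (2).

If the fibration is isotrivial, then after enlarging $K$ the surface $X$ is dominated by a product of curves $C\times D$ with a point $c\in C(K)$. Pullback on geometric Brauer groups has finite kernel, so it suffices to treat $X=C\times D$. This case is known through Faltings' theorem, but it also follows directly. Let $\alpha\in\Br_\nr(X)$, and take $d$ from Lemma~\ref{restrict} for the curve $c\times D$. The class $d\alpha-\mathrm{pr}_2^*(d\alpha|_{c\times D})$ is unramified and vanishes on the fibre $c\times D$. By Theorem~D\,(1) and Tsen's theorem, a fixed multiple of $\alpha$ vanishes in $\Br(\ov X)$. Now apply Theorem~\ref{quoted}\,(i).

In case (3), let $\sigma$ be the automorphism. For $\alpha\in\Br_\nr(X)$, the class $\alpha-\sigma^*\alpha$ vanishes on the fixed ample divisor. By Theorem~D\,(2) it lies in a fixed finite group. So a fixed multiple of $\Br_\nr(X)$ maps into $\Br(\ov X)^\sigma$. The Hodge structure $\rH^2(X(\bbC),\bbQ)^\sigma$ has no $(2,0)$-part, so it is spanned by divisor classes. Hence $\sigma-1$ is invertible on $\rH^2(X(\bbC),\bbQ)/\NS(\ov X)_\bbQ$, and $\Br(\ov X)^\sigma$ is finite. Theorem~\ref{quoted}\,(i) completes the proof.
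\end{proof}

\begin{proof}[Proof of Corollary~C]
The group $\Br(\ov X)$ is a birational invariant, and it is finite if $p_g=0$. By the classification of surfaces, a surface not of general type with $p_g>0$ is geometrically birational to an abelian surface, a K3 surface or a surface with a genus one fibration. The first two cases are treated in \cite{SZ}, and the third is Theorem~B\,(1).

For the second claim, let $\rho\colon X\to C$ be a smooth projective model of $E$. It has a fibre whose components are geometrically rational. As in the proof of Corollary~E, a fixed multiple of $\Br_\nr(X)$ vanishes on these components. By Theorem~D\,(1), the image of $\Br_\nr(X)$ in $\rH^1(F,E)$ has finite exponent. By Theorem~\ref{quoted}\,(iii) so has $\Sha(E/F)$, which is therefore finite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An1} Y.~Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. \textbf{305} (1996), 205--248.

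\bibitem{An2} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996), 5--49.

\bibitem{An3} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, Geometric aspects of Dwork theory, de Gruyter, 2004, 55--112.

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Bo1} J.-B.~Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{32} (1999), 241--312.

\bibitem{Bo2} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{Bo3} J.-B.~Bost, \emph{Algebraization, transcendence, and $D$-group schemes}, Notre Dame J. Form. Log. \textbf{54} (2013), 377--434.

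\bibitem{BC} J.-B.~Bost and F.~Charles, \emph{Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.

\bibitem{Ce} K.~\v{C}esnavi\v{c}ius, \emph{Purity for the Brauer group}, Duke Math. J. \textbf{168} (2019), 1461--1486.

\bibitem{CC} D.\,V.~Chudnovsky and G.\,V.~Chudnovsky, \emph{Pad\'e approximations and Diophantine geometry}, Proc. Nat. Acad. Sci. USA \textbf{82} (1985), 2212--2216.

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and A.\,N.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{dJ1} A.\,J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{dJ2} A.\,J.~de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997), 599--621.

\bibitem{DWW} L.~Duan, X.~Wang and A.~Weiss, \emph{Five-dimensional compatible systems and the Tate conjecture for elliptic surfaces}, preprint, 2024.

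\bibitem{EKQ} V.~Ertl, T.~Keller and Y.~Qin, \emph{Comparison of different Tate conjectures}, arXiv:2012.01337.

\bibitem{Fa} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{HLR} G.~Harder, R.\,P.~Langlands and M.~Rapoport, \emph{Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen}, J. reine angew. Math. \textbf{366} (1986), 53--120.

\bibitem{La} S.~Lang, \emph{Algebraic number theory}, second ed., Springer, 1994.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{MW} D.~Masser and G.~W\"ustholz, \emph{Isogeny estimates for abelian varieties, and finiteness theorems}, Ann. of Math. \textbf{137} (1993), 459--472.

\bibitem{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012), 2167--2206.

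\bibitem{MR} D.~McKinnon and M.~Roth, \emph{Seshadri constants, Diophantine approximation, and Roth's theorem for arbitrary varieties}, Invent. Math. \textbf{200} (2015), 513--583.

\bibitem{Mo} B.~Moonen, \emph{On the Tate and Mumford--Tate conjectures in codimension $1$ for varieties with $h^{2,0}=1$}, Duke Math. J. \textbf{166} (2017), 739--799.

\bibitem{OS} M.~Orr and A.\,N.~Skorobogatov, \emph{Finiteness theorems for K3 surfaces and abelian varieties of CM type}, Compos. Math. \textbf{154} (2018), 1571--1592.

\bibitem{Qin} Y.~Qin, \emph{On the Brauer groups of fibrations II}, arXiv:2103.06910.

\bibitem{SZ} A.\,N.~Skorobogatov and Yu.\,G.~Zarhin, \emph{A finiteness theorem for the Brauer group of abelian varieties and K3 surfaces}, J. Algebraic Geom. \textbf{17} (2008), 481--502.

\bibitem{Ta1} J.~Tate, \emph{Algebraic cycles and poles of zeta functions}, Arithmetical Algebraic Geometry, Harper \& Row, 1965, 93--110.

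\bibitem{Ta2} J.~Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki \textbf{9}, exp.~306 (1966), 415--440.

\end{thebibliography}

\end{document}
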